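\documentclass{amsart}
\usepackage{amssymb,amsthm}
\allowdisplaybreaks

\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\CS}{\mathcal{S}}
\newcommand{\CF}{\mathcal{F}}
\newcommand{\CT}{\mathcal{T}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\pv}{\mathrm{p.v.}\!}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\ex}{ex}
\DeclareMathOperator{\dv}{div}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rmk}{Remark}

\begin{document}

\title[Compactness and convergence for the M\"obius energy]{The M\"obius energy of knots: Compactness of critical points and convergence of the gradient flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the critical knots of O'Hara's M\"obius energy below any given energy level form a smoothly compact set modulo M\"obius transformations. In particular, the critical values are discrete. We also prove that every solution of the gradient flow which exists for all time converges, without rescaling, to a critical knot. The convergence is smooth whenever the limit is not a round circle. Neither result assumes smallness, symmetry, minimality or a particular knot type. Both come from a concentration-compactness analysis combined with a repulsion estimate between different scales.
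\end{abstract}

\maketitle

\section{Introduction}

Let $\gamma\subset\R^3$ be a smooth knot with length $L$, unit tangent $\tau$, curvature vector $\kappa$ and intrinsic distance $d_\gamma$. Its M\"obius energy \cite{OH}, normalised to vanish on round circles, is
\[
E(\gamma)=\iint_{\gamma\times\gamma}\Big(\frac1{|x-y|^2}-\frac1{d_\gamma(x,y)^2}\Big)\,ds_x\,ds_y-4\,.
\]
Freedman, He and Wang \cite{FHW} showed that $E$ is invariant under M\"obius transformations and that its $L^2$-gradient is
\begin{equation}\label{EQH}
\HH(x)=2\,\pv\int_\gamma\Big(\frac{2P(y-x)}{|y-x|^2}-\kappa(x)\Big)\frac{ds_y}{|y-x|^2}\,,
\end{equation}
where $P$ projects onto the normal plane at $x$. A knot is \emph{critical} if $\HH=0$. Examples are the minimisers in prime knot types \cite{FHW} and the symmetric knots of \cite{KK,BGRM}.

Freedman, He and Wang also proposed to deform knots by the flow
\begin{equation}\label{EQflow}
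\partial_t\gamma=-\HH\,.
\end{equation}
Its local theory is due to He \cite{He} and Blatt \cite{B12,B20}. The estimate in the next statement is a special case of \cite[Theorem 3.1]{B20}.

\begin{thm}[Local existence and smoothing]\label{TMlocal}
Every smooth knot $\gamma_0$ is the initial value of a maximal smooth solution $(\gamma_t)_{t\in[0,T)}$ of \eqref{EQflow}. If $E(\gamma_0)\le\Lambda$ and $|\kappa|\le1/\rho$ at time $t_0$, then $T>t_0+c\rho^3$ and
\[
|\partial_s^j\kappa|\le C_j(t-t_0)^{-(j+1)/3}\qquad\text{for }0<t-t_0\le c\rho^3,
\]
where $c>0$ and the $C_j$ depend only on $\Lambda$.
\end{thm}

Because $E$ is scale invariant, part of a knot can shrink to a point at bounded cost. This has left two basic problems open. Can critical knots of bounded energy split into pieces living at different scales? Does a solution of \eqref{EQflow} with $T=\infty$ converge? Our main results answer both questions.

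\begin{thm}[Compactness of critical knots]\label{TMcompact}
Let $\gamma_k$ be critical knots with $E(\gamma_k)\le\Lambda$. Then there are M\"obius transformations $\Phi_k$ such that a subsequence of $\Phi_k(\gamma_k)$ converges smoothly to an embedded critical knot. Moreover, $E$ has only finitely many critical values in $[0,\Lambda]$.
\end{thm}

\begin{thm}[Convergence of global solutions]\label{TMflow}
Let $\gamma_t$ be a smooth solution of \eqref{EQflow} with $T=\infty$. Then
\[
\int_0^\infty\|\partial_t\gamma\|_{L^2}\,dt<\infty\,,
\]
and $\gamma_t$ converges in the Hausdorff distance to a smooth critical knot $\gamma_\infty$ as $t\to\infty$. The convergence is smooth, and so preserves the knot type, unless $\gamma_\infty$ is a round circle and $\lim E(\gamma_t)>0$.
\end{thm}

\begin{rmk}[Earlier results]
The compactness theorems of \cite{FHW,BGRM} give weak convergence, and the pulling tight of a knot is excluded there by primeness, together with minimality or symmetry. Convergence of \eqref{EQflow} was known near local minimisers, for solutions which start close to a critical knot and stay above its energy \cite{B12,B18}, and for planar curves \cite{B20}. For arbitrary data it was known for O'Hara's subcritical energies \cite{B18}, which cannot concentrate.
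\end{rmk}

The two theorems follow from a pair of a priori estimates.

\begin{thm}[Curvature estimate]\label{TMcurv}
Let $\gamma$ be a smooth knot with $E(\gamma)\le\Lambda$ whose Hausdorff distance from every round circle is at least $\delta L$. Then
\[
L\|\kappa\|_\infty\le C(\Lambda,\delta)\big(1+L^3\|\HH\|_2^2\big)\,.
\]
\end{thm}

\begin{thm}[Global gradient inequality]\label{TMloj}
Let $\CS$ be the set of finite sums of critical values of $E$. For every $\Lambda$ there are $\alpha>0$ and $C<\infty$ such that all smooth knots with $E(\gamma)\le\Lambda$ satisfy
\[
\dist(E(\gamma),\CS)\le C\big(L^{3/2}\|\HH\|_2\big)^{1+\alpha}\,.
\]
\end{thm}

\begin{rmk}
Circles have to be excluded in Theorem \ref{TMcurv}, since the M\"obius images of any critical knot accumulate at them. We do not decide whether the exceptional case of Theorem \ref{TMflow} occurs, and we do not address which solutions have $T=\infty$. Our constants come from compactness arguments and are not explicit.
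\end{rmk}

Two of our lemmas have analogues in the concentration-compactness scheme used by Metzger, Wheeler and Wheeler \cite{MWW} for the Willmore flow in a Riemannian space, which builds on \cite{KS}. It has two parts. Curvature is estimated wherever the energy has small concentration. Separately, a localised area is controlled by integrating the speed, so that the first estimates remain applicable. The loose counterparts here are Lemmas \ref{LMconc} and \ref{LMarea}.

The new step deals with the case of concentration. Two pieces of a knot separated by a long neck interact, to leading order, through the product of their excess lengths. This product is positive, and the remaining terms are too small to balance it. The repulsion agrees with the experiments behind the conjecture of Kusner and Sullivan \cite{KuSu} that composite knot types have no minimisers, a conjecture which we do not settle.

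Several ideas come from other problems. Interaction energies of connected sums were used by Bauer and Kuwert \cite{BK}, conservation laws on necks by Bernard and Rivi\`ere \cite{BR}, and repulsion between bubbles by Topping \cite{To}. Gradient inequalities near bubble trees appear in \cite{To,MRS}, and their use for convergence goes back to Simon \cite{Si}.

\section{Notation and background.}

From now on a knot is a smooth embedded oriented circle in $\R^3\cup\{\infty\}$. It is \emph{long} if it contains $\infty$ and \emph{bounded} otherwise. We write $\iota(x)=x/|x|^2$, $B_\rho=B_\rho(0)$ and $A_M=\{1/M<|x|<M\}$. The \emph{axis} is $\R e_1$, and $x=\bar x+x^\perp$ with $\bar x=x_1e_1$.

All knots have energy at most $\Lambda$, and the constants $c,C>0$ may depend on $\Lambda$. In arguments with sequences they may depend on the sequence but not on its index $k$. We often suppress $k$, and we pass to subsequences without relabelling. Convergence of curves refers to arclength parametrisations, and $f\asymp h$ means $ch\le f\le Ch$.

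The cosine formula of Doyle and Schramm (see \cite{KuSu}) reads
\begin{equation}\label{EQcos}
E(\gamma)=\iint\frac{1-\cos\theta}{|x-y|^2}\,ds_x\,ds_y\,,\qquad
\frac{\cos\theta}{|x-y|^2}=\partial_{s_x}\partial_{s_y}\log|x-y|\,.
\end{equation}
Here $\theta$ is the angle between $-\tau(x)$ and the tangent of $\iota(\gamma-x)$ at $\iota(y-x)$. The integrand is a non-negative M\"obius invariant measure, so \eqref{EQcos} applies to long knots as well. We denote its integral over $(\gamma\cap U)^2$ by $E(\gamma;U)$. By \cite{OH,FHW}, knots of bounded energy are chord-arc curves:
\begin{equation}\label{EQca}
d_\gamma(x,y)\le C|x-y|\,,\qquad\text{and so}\qquad \operatorname{length}(\gamma\cap B_\rho(x))\le C\rho\,.
\end{equation}

For $X\in C_c^\infty(\R^3,\R^3)$ put $\dv_\tau X=\ip{D_\tau X}{\tau}$. The first variation formula \cite[Lemma 6.1]{FHW} is
\begin{equation}\label{EQvar}
\begin{gathered}
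\int_\gamma\ip{\HH}{X}\,ds=\iint\frac{b_X(x,y)}{|x-y|^2}\,ds_x\,ds_y\,,\\
b_X=\dv_\tau X(x)+\dv_\tau X(y)-2\frac{\ip{X(x)-X(y)}{x-y}}{|x-y|^2}\,.
\end{gathered}
\end{equation}
For a conformal Killing field $Z$ we have $b_Z=0$. For a M\"obius transformation $\Phi$ with conformal factor $|\Phi'|$ we have
\begin{equation}\label{EQcov}
|\HH_{\Phi(\gamma)}|\circ\Phi=|\Phi'|^{-2}|\HH_\gamma|\,,\qquad\text{in particular}\qquad\|\HH_{\gamma/\rho}\|_2=\rho^{3/2}\|\HH_\gamma\|_2\,.
\end{equation}
If two knots agree near $x$, then \eqref{EQH} gives
\begin{equation}\label{EQdiff}
\HH_\gamma-\HH_{\tilde\gamma}=2P\nabla U-2\kappa U\quad\text{at }x\,,\qquad
U(x)=\Big(\int_{\gamma\setminus\tilde\gamma}-\int_{\tilde\gamma\setminus\gamma}\Big)\frac{ds_y}{|x-y|^2}\,.
\end{equation}

Let $|D|=(-\partial^2)^{1/2}$. For a parametrised bounded knot,
\begin{equation}\label{EQql}
\HH=\tfrac{2\pi}3|\gamma'|^{-3}P|D|^3\gamma+\mathcal R(\gamma)\,,
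\end{equation}
where $\mathcal R$ is an analytic map from the regular embedded curves in $C^{2,1/4}$ to $L^2$ \cite{He,B12}. Critical points of finite energy are smooth \cite{He,BRS}.

The \emph{excess} $\ex(I)$ of an arc $I$ is its length $|I|$ minus the distance between its endpoints. It increases under inclusion of arcs, is lower semicontinuous, and vanishes only for segments. The arc lies within distance $\sqrt{|I|\ex(I)}$ of its chord.

Finally we fix
\[
a=\tfrac74\,,\qquad W(\rho)=\max\{\rho,1/\rho\}^a\,,
\]
and measure closeness to the axis by the condition
\begin{equation}\label{EQW}
|x^\perp|\le\omega|x|W(|x|)\qquad\text{on }\gamma\,.
\end{equation}
If $\gamma$ satisfies \eqref{EQW}, then so does $\iota(\gamma)$, and $\gamma/\rho$ satisfies it with $\omega W(\rho)$ in place of $\omega$. Since $a<2$, summing over dyadic annuli with \eqref{EQca} gives
\begin{equation}\label{EQL1}
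\int_\gamma\frac{|x^\perp|}{1+|x|^4}\,ds\le C\omega\,.
\end{equation}

\section{Local estimates with small concentration of energy.}

We begin with a local form of He's decomposition of $\HH$. Lemmas \ref{LMthird} and \ref{LMgraph} use the energy bound only through \eqref{EQca}.

\begin{lem}\label{LMthird}
Let $\gamma$ be parametrised by arclength, with $10\le L\le\infty$ and $\kappa_0:=\sup_{[-4,4]}|\kappa|\le1$. Put
\[
\CT=\sup_{|s|\le2}\int_{\gamma\setminus\gamma([s-1,s+1])}\frac{|P(y-\gamma(s))|}{|y-\gamma(s)|^4}\,ds_y\le C\,.
\]
Then
\begin{align*}
\|\kappa'\|_{L^2(-1,1)}&\le C\big(\|\HH\|_{L^2(-2,2)}+\kappa_0+\CT\big)\,,\\
\|\HH\|_{L^2(-1,1)}&\le C\big(\|\kappa'\|_{L^2(-2,2)}+\kappa_0+\CT\big)\,.
\end{align*}
\end{lem}
\begin{proof}
Let $|s|\le2$ and $\Delta=\gamma(s+w)-\gamma(s)$. The part of \eqref{EQH} with $|w|>1$ is $O(\kappa_0+\CT)$. For $|w|\le1$ we have $|\Delta|^2=w^2(1+O(\kappa_0^2w^2))$ and $P\Delta=O(\kappa_0w^2)$. Hence $\HH=PQ+O(\kappa_0+\CT)$, where
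\[
Q(s)=2\,\pv\int_{-1}^1\Big(2\frac{\Delta-w\tau(s)}{w^2}-\kappa(s)\Big)\frac{dw}{w^2}\,.
\]
Taylor's formula and Fubini's theorem give
\begin{align*}
Q&=\frac23\,\pv\int_{-1}^1\frac{\kappa(s+w)-\kappa(s)}{w^2}\,dw+O(\kappa_0)\,,\\
\ip{Q}{\tau}&=-\frac23\,\pv\int_{-1}^1\frac{|\tau(s+w)-\tau(s)|^2}{w^3}\,dw+O(\kappa_0^2)\,.
\end{align*}
The operator with kernel $(f(t)-f(s))^2/(t-s)^3$ is bounded on $L^2$ with norm at most $C\|f'\|_\infty^2$ \cite{CM}. Applying it to the indicator function of $[-3,3]$ shows that $\|\ip Q\tau\|_{L^2(-2,2)}\le C\kappa_0^2$.

Take $\chi\in C_c^\infty(-2,2)$ with $\chi=1$ on $[-1,1]$. Moving $\chi$ inside the first singular integral produces $\chi'$ times a truncated Hilbert transform of $\kappa$, and a term $O(\kappa_0)$. Therefore
\[
\big\|\chi\HH+\tfrac{2\pi}3|D|(\chi\kappa)\big\|_{L^2(\R)}\le C(\kappa_0+\CT)\,.
\]
Both estimates follow from Plancherel's theorem.
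\end{proof}

A sequence $\gamma_k$ has a \emph{bubble} at $y_k$ of size $\mu_k$ if $(\gamma_k-y_k)/\mu_k$ converges in $C^2_{\rm loc}$ to a complete unbounded chord-arc curve which is not a line.

\begin{lem}[Concentration and regularity]\label{LMconc}
There is an $\varepsilon_0=\varepsilon_0(\Lambda)\in(0,\frac12)$ such that the following hold.
\begin{enumerate}
\item[(i)] Suppose $\gamma_k$ has length at least $c$, $\|\HH\|_2\le C$ and $|\kappa(x_k)|\to\infty$. Then a subsequence has a bubble at points $y_k\in\gamma_k$ with $|y_k-x_k|\to0$, of size $|\kappa(y_k)|^{-1}\to0$.
\item[(ii)] If $x\in\gamma$, $\rho\le L$, $\rho^{3/2}\|\HH\|_2\le1$ and $E(\gamma;B_\rho(x))\le\varepsilon_0$, then $\rho|\kappa(x)|\le C$.
\item[(iii)] Suppose $\gamma_k$ are long knots through $0$ with $\|\HH\|_2\to0$ and $E(\gamma_k;A_M)\to0$ for all $M$. Then a subsequence converges to a line through $0$, in $C^2$ on every $A_M$.
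\item[(iv)] If $L=1$ and $\|\HH\|_2\le1$, then $\|\kappa\|_2^2\le C\|\kappa\|_\infty$.
\end{enumerate}
\end{lem}
\begin{proof}
For (i), let $y_k$ maximise $\big(|\kappa(x_k)|^{-1/2}-|y-x_k|\big)|\kappa(y)|$. The rescaled curves have $|\kappa(0)|=1$, and $|\kappa|\le2$ on balls of diverging radius. Lemma \ref{LMthird} bounds them in $H^3_{\rm loc}$, so a subsequence converges in $C^2_{\rm loc}$.

Next, consider a complete unbounded chord-arc curve which is $C^1$ off one point and has zero energy. Invert it about a regular point $x$. Since $\theta=0$, the images of both half-curves have constant tangent $-\tau(x)$, and both tend to the centre of inversion. So the curve is a line.

If (ii) failed for all $\varepsilon_0$ and $C$, we could scale $\rho$ to $1$ and obtain from (i) a bubble of zero energy, which we have just excluded. In (iii), the curvature is bounded on each $A_M$ by (ii). Lemma \ref{LMthird} gives the convergence, and the limit has zero energy.

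For (iv), let $\rho\le1$. By (ii), the set $\{|\kappa|>C/\rho\}$ is covered by at most $\Lambda/\varepsilon_0$ balls of radius $2\rho$, so its length is at most $C\rho$. Now integrate the distribution function of $|\kappa|$.
\end{proof}

A bubble cannot be straightened by an inversion. More precisely, suppose there is a bubble at $y_k$ of size $\mu_k$, and let $z_k\in\R^3$ be arbitrary. Along a subsequence there are arcs $I_k\subset\gamma_k\cap B_{C\mu_k}(y_k)$ with
\begin{equation}\label{EQbub}
\ex\big(\iota(I_k-z_k)\big)\ge\frac{c\,\mu_k}{(\mu_k+|y_k-z_k|)^2}\,.
\end{equation}
Indeed, after normalisation by similarities the inversions converge to a M\"obius transformation, and no M\"obius image of the limit curve is a line.

\begin{lem}\label{LMgraph}
Fix $M\ge2$ and assume \eqref{EQW} with $\omega\le1$. Suppose that $\gamma\cap A_{2M}$ is the graph of a function $u$ over two intervals, one in each half of the axis, with $\|u\|_{C^2}\le1$. Then
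\begin{align*}
\|u\|_{H^3(A_M)}&\le C_M\big(\omega+\|\HH\|_{L^2(A_{2M})}\big)\,,\\
\|\HH\|_{L^2(A_M)}&\le C_M\big(\omega+\|u\|_{H^3(A_{2M})}\big)\,.
\end{align*}
The graph hypothesis holds if $\gamma$ meets both complementary components of $A_{4M}$ and $\omega$ is small in terms of $M$, $\|\kappa\|_{L^\infty(A_{4M})}$ and $\|\HH\|_{L^2(A_{4M})}$.
\end{lem}
\begin{proof}
At a point $x$ of the graph, $|P(y-x)|\le|y^\perp|+|x^\perp|+|u'||y-x|$. Let $I_h$ be an interval whose radius $h\le1$ is a small fixed fraction of its distance to the boundary. Lemma \ref{LMthird} at scale $h$ and \eqref{EQL1} give
\[
h^{5/2}\|u'''\|_{L^2(I_{h/2})}\le C_M\Big(\sup_{I_{4h}}\big(h^2|u''|+h|u'|\big)+\omega+\|\HH\|_{L^2(A_{2M})}\Big)\,.
\]
The left side controls $h^{5/2}$ times the $C^{1/2}$-seminorm of $u''$. Since $|u|\le C_M\omega$, the interpolation inequality for interior H\"older norms \cite[Lemma 6.32]{GT} absorbs the supremum. This proves the first estimate. The second follows directly from Lemma \ref{LMthird} and the same bound for $\CT$.

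For the last assertion, Lemma \ref{LMthird} bounds $\gamma$ in $C^{2,1/2}$ on $A_{3M}$. By interpolation $\tau^\perp$ and $\kappa$ are small, so $\gamma\cap A_{2M}$ is a union of graphs. By \eqref{EQca} there is at most one over each half of the axis, and $\gamma$ crosses the annulus at least twice.
\end{proof}

The motion of a knot will be controlled through the area it sweeps out (compare \cite{MM}). For bounded knots put
\[
\CF(\gamma,\tilde\gamma)=\sup\Big\{\int_\gamma\xi-\int_{\tilde\gamma}\xi\;:\;\xi\text{ a smooth $1$-form},\ |d\xi|\le1\Big\}\,,\qquad\CF(\gamma)=\CF(\gamma,\emptyset)\,.
\]

\begin{lem}[Control on the swept area]\label{LMarea}
If $x\in\gamma$, $\rho\le cL$ and $\tilde\gamma$ misses $\overline{B_\rho(x)}$, then $\CF(\gamma,\tilde\gamma)\ge c\rho^2$. Moreover $\CF(\gamma)\asymp L^2$, and solutions of \eqref{EQflow} satisfy
\[
\CF(\gamma_{t_1},\gamma_{t_2})\le\int_{t_1}^{t_2}L^{1/2}\|\HH\|_2\,dt\,.
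\]
\end{lem}
\begin{proof}
By \eqref{EQca}, the signed arclength from $x$ is $C$-Lipschitz on $\gamma\cap B_\rho(x)$. Extend it to a $C$-Lipschitz function $f$ on $\R^3$, and put $\phi=(\rho-|\cdot-x|)_+$. Then $\int_\gamma\phi\,df\ge\rho^2$ and $|d\phi\wedge df|\le C$. Mollifying $\phi$ and $f$ proves the first claim and the lower bound for $\CF(\gamma)$. The remaining bounds follow from Stokes' theorem, applied to a cone over $\gamma$ and to the surface swept out by the flow.
\end{proof}

\section{Decay estimates on necks.}

Conformal invariance makes the linearised equation hold across the origin, whatever the knot looks like there.

\begin{lem}\label{LMliou}
Let $\gamma_k$ satisfy \eqref{EQW} with $\omega_k\to0$. Suppose that for every $M$ and all large $k$ the graph hypothesis of Lemma \ref{LMgraph} holds, with functions $u_k$, and that $\|\HH\|_{L^2(B_M)}=o(\omega_k)$. Then a subsequence of $u_k/\omega_k$ converges locally uniformly on $\R\setminus\{0\}$ to a single polynomial of degree at most two.
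\end{lem}
\begin{proof}
By Lemma \ref{LMgraph}, $u_k/\omega_k$ converges weakly in $H^3_{\rm loc}(\R\setminus\{0\})$ to some $u$ with $|u(t)|\le|t|W(|t|)$. Let $\psi\in C_c^\infty(\R,e_1^\perp)$ equal $p+tm+t^2q$ near $0$. The field
\[
Z(x)=p+x_1m-\ip mxe_1+|x|^2q-2\ip qxx
\]
is conformal Killing and restricts to this polynomial on the axis. Choose a smooth $X$ with $X(te_1)=\psi(t)$ which equals $Z$ on a ball $B_{2\rho_0}$ and is supported in a ball $B_{R_0}$.

For small $h>0$ let $\zeta_h$ be a cutoff function which equals $1$ for $2h\le|t|\le1/(2h)$ and vanishes unless $h<|t|<1/h$. Let $\tilde\gamma_k$ be the entire graph of $\zeta_hu_k$. We compare \eqref{EQvar} for $\gamma_k$ and $\tilde\gamma_k$.

We have $b_X=0$ if both points lie in $B_{2\rho_0}$, or if both lie outside $B_{R_0}$. Up to symmetry, the difference therefore comes from pairs with
\[
|x|\le3h,\ \ |y|\ge2\rho_0\qquad\text{or}\qquad|x|\le R_0,\ \ |y|\ge1/(3h)\,.
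\]
The component $X_1$ vanishes on the axis, so $|X_1|+|\partial_1X_1|\le C|x^\perp|$. In $B_{\rho_0}$ we have $\dv_\tau X=\partial_1X_1$ for every $\tau$. Outside $B_{\rho_0}$, both $X_1$ and $\dv_\tau X$ are $O(\omega_k)$ on the curves. On the pairs above, and for either curve, it follows that
\[
\frac{|b_X|}{|x-y|^2}\le C\,\frac{\omega_k+|x^\perp|}{|y|^2}+C\,\frac{|y^\perp|}{|y|^4}\,.
\]
By \eqref{EQca} and \eqref{EQW} the integral over these pairs is at most $C\omega_kh^{2-a}$, with $C$ independent of $h$.

For fixed $h$, the expansion in the proof of Lemma \ref{LMthird}, taken over all $w\in\R$, gives $\HH_{\tilde\gamma_k}=-\frac{2\pi}3P|D|\kappa+O(\omega_k^3)$. Dividing by $\omega_k$ and letting $k\to\infty$, we obtain $|\int\ip{\zeta_hu}{|D|^3\psi}|\le Ch^{2-a}$. Since $|D|^3\psi=O((1+|t|)^{-4})$, we may let $h\to0$ and conclude that $\int\ip u{|D|^3\psi}=0$.

The distribution $|D|^3u$ is thus a finite combination of derivatives of $\delta_0$ of orders $j\ge3$. Test it with $\epsilon^j\psi(\cdot/\epsilon)$, where now $\psi$ is a multiple of $t^j$ near $0$. By dominated convergence the result tends to zero with $\epsilon$, so every coefficient vanishes. Hence $|D|^3u=0$, and by density this holds against Schwartz functions. The Fourier transform of $u$ is then supported at the origin, so $u$ is a polynomial. Its degree is at most two because $1+a<3$.
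\end{proof}

Circles close to the axis are, up to rotation, the zero sets of maps
\begin{equation}\label{EQF}
F(x)=x^\perp-p_0-|x|^2q_0\,,\qquad p_0,q_0\in e_1^\perp\,.
\end{equation}

\begin{lem}\label{LMstraight}
Let $\gamma$ be a long knot through $0$ on which $|F|\le\omega|x|W(|x|)$, with $\omega$ small, and put $\eta=\omega^{1/a}$. Then $|p_0|+|q_0|\le C\eta$. There is a M\"obius transformation
\begin{equation}\label{EQPhi}
\Phi(x)=\iota\big(\iota(x-p)-q\big)
\end{equation}
with $|p|+|q|\le C\eta$ and $\Phi^\perp=|\Phi'|\,BF$, where $B$ is a matrix with $|B-I|\le C\eta^2$. The knot $\Phi(\gamma)$ satisfies \eqref{EQW} with $C\omega$.
\end{lem}
\begin{proof}
Points of $\gamma$ with $|x|=\eta^{\pm1}$ give $|p_0+\eta^{\pm2}q_0|\le2\eta^{\pm1}$, which implies the first claim. Let $p$ be the small solution of $p=p_0+|p|^2q_0$, and put $B=(I-2q_0\otimes p)^{-1}$ and $q=Bq_0$. With $z=x-p$ we have $BF(x)=z^\perp-|z|^2q$ and
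\[
\Phi(x)=|\Phi'(x)|\,(z-|z|^2q)\,,\qquad|\Phi'(x)|^{-1}=1-2\ip qz+|q|^2|z|^2\,.
\]
Fix a large constant $M$. If $M\eta\le|\Phi(x)|\le1/(M\eta)$, then $|\Phi(x)|\asymp|x|$ and $|\Phi'(x)|\asymp1$, and \eqref{EQW} follows. Elsewhere $\omega W(|\Phi(x)|)\ge M^{-a}$ and it is trivial.
\end{proof}

Let $\gamma$ be a long knot through $0$ with $\|\HH\|_2\le g$. We call a radius $\rho$ \emph{$\varepsilon$-flat} if
\[
g\rho^{3/2}\le\varepsilon\qquad\text{and}\qquad E(\gamma/\rho;A_{1/\varepsilon})\le\varepsilon\,.
\]

\begin{prop}[Decay on a neck]\label{PRdecay}
There are $\varepsilon_1\in(0,\varepsilon_0]$ and $C$, depending only on $\Lambda$, with the following property. Suppose that every $\rho\in[\mu,R]$ is $\varepsilon_1$-flat, and that for some line $l$ through $0$
\begin{equation}\label{EQouter}
\dist(x,l)\le\sigma|x|^2/R\qquad\text{on }\gamma\setminus B_R\,.
\end{equation}
Put
\[
w(\rho)=(\mu/\rho)^a+g\rho^{3/2}+\sigma(\rho/R)^a\,.
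\]
Then for every $r\in[\mu,R]$ there is, after a rotation, a map \eqref{EQF} such that $|F|\le Cw(r)|x|W(|x|)$ on $\gamma/r$.
\end{prop}
\begin{proof}
Otherwise take counterexamples with $\varepsilon_1=1/k$ and $C=k$, scaled so that $r=1$. By Lemma \ref{LMconc}(iii) we may assume that they converge to the axis. The circle or line through the points of $\gamma$ above $x_1=-1,1,2$ is given by $x^\perp=p_0+x_1m+|x|^2q_0$, with coefficients tending to zero. A small rotation removes $m$, and we let $F$ be the resulting map. The supremum
\[
\Omega=\sup_\gamma\frac{|F(x)|}{|x|W(|x|)}
\]
is attained because $a>1$, say at a point with $|x|=\rho$. We have $\Omega\to0$ and $w(1)=o(\Omega)$.

Put $\omega=\Omega W(\rho)$ and $F^*(x)=F(\rho x)/\rho$. By Lemma \ref{LMstraight}, the coefficients $p_0/\rho$ and $\rho q_0$ of $F^*$ are $O(\omega^{1/a})$. Evaluating at the maximum point gives $\omega\le1+C\omega^{1/a}$. So $\omega$ and these coefficients are bounded. On $\gamma/\rho$ we have
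\begin{equation}\label{EQFstar}
|F^*(x)|\le\omega|x|\frac{W(\rho|x|)}{W(\rho)}\le\omega|x|W(|x|)\,,
\end{equation}
with equality at a point of the unit sphere. Moreover $w(\rho)\le w(1)W(\rho)=o(\omega)$, and in particular $\rho/\mu\to\infty$.

We claim that $\gamma/\rho$ converges to a line through $0$, and that along it $F^*/\omega$ converges to a polynomial $f$ of degree at most two, locally uniformly away from $0$.

If $\rho/R\to\infty$, then $\sigma\rho/R\le w(\rho)=o(\omega)$. By \eqref{EQouter}, on each annulus $\gamma/\rho$ lies within $o(\omega)$ of $l$. The claim follows, since $F^*$ is quadratic on $l$ and has bounded coefficients.

If $\rho/R$ is bounded, then $\rho$ is comparable to a $(1/k)$-flat radius, and Lemma \ref{LMconc}(iii) applies to $\gamma/\rho$. When $\omega\ge c$ this proves the claim. When $\omega\to0$, apply Lemma \ref{LMstraight} to \eqref{EQFstar}. The maps $\Phi$ tend to the identity and $g\rho^{3/2}=o(\omega)$, so Lemma \ref{LMliou} applies to $\Phi(\gamma/\rho)$. The claim follows from $\Phi^\perp=|\Phi'|BF^*$.

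The polynomial $f$ is not zero, by the equality case of \eqref{EQFstar}. If $\rho\to\infty$, then \eqref{EQFstar} gives $|f(t)|\le|t|^{1+a}$ for all $t\ne0$. If $\rho\to0$, it gives $|f(t)|\le|t|^{1-a}$. If $\rho$ has a positive finite limit, then $f$ has three distinct zeros. Since $a>1$, each case forces $f=0$, a contradiction.
\end{proof}

\section{Repulsion across a neck.}

We call a knot $\Gamma$ an \emph{$\omega$-neck} if it satisfies \eqref{EQW} and $\Gamma\cap A_{40}$ is a graph as in Lemma \ref{LMgraph} with $\|u\|_{H^3}\le\omega$. Here $\omega$ is always small.

Fix a cutoff function $\zeta$ which vanishes for $\frac13\le|t|\le3$ and equals $1$ for $|t|\le\frac14$ and for $|t|\ge4$. Replacing $u$ by $\zeta u$ gives a knot $\hat\Gamma$. Let $\Gamma^-$ agree with $\hat\Gamma$ inside $B_1$ and with the axis outside. Let $\Gamma^+$ agree with the axis inside $B_1$ and with $\hat\Gamma$ outside. These three knots are $C\omega$-necks and satisfy \eqref{EQca}. We put
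\[
\ell^-=\ex\big(\Gamma^-\cap\overline{B_1}\big)\,,\qquad\ell^+=\ex\big(\iota(\Gamma^+)\cap\overline{B_1}\big)\,.
\]

\begin{lem}\label{LMcut}
Every $\omega$-neck satisfies
\begin{gather}
|E(\Gamma)-E(\Gamma^-)-E(\Gamma^+)|\le C(\ell^-\ell^++\omega^2)\,,\label{EQsplit}\\
\ell^-\ell^+\le C\int_{\Gamma\cap B_{1/8}}|\HH|\,|Px|\,ds+C\omega^2\,,\label{EQpoho}
\end{gather}
and, on $\Gamma\cap B_{1/8}$,
\begin{equation}\label{EQinner}
|\HH_\Gamma-\HH_{\Gamma^-}|\le C(\ell^++\omega)+C|\kappa|\big(\ell^++\omega^2+\omega|x|\big)\,.
\end{equation}
\end{lem}
\begin{proof}
Along the linear path from $u$ to $\zeta u$, Lemma \ref{LMgraph} gives $\|\HH\|_{L^2(A_{20})}\le C\omega$. Hence $|E(\Gamma)-E(\hat\Gamma)|\le C\omega^2$.

Let $\nu^-$ be arclength on $\Gamma^-$ minus arclength on the axis, and define $\nu^+$ likewise for $\iota(\Gamma^+)$. Both measures are supported in $B_{1/2}$. The axis has zero energy, so in $E(\hat\Gamma)-E(\Gamma^-)-E(\Gamma^+)+E(\R e_1)$ only pairs separated by the unit sphere survive. For these pairs the cosine terms in \eqref{EQcos} cancel, because they depend only on the endpoints of the arcs. Substituting $y=\iota(z)$ in the remaining terms, we find
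\[
E(\hat\Gamma)-E(\Gamma^-)-E(\Gamma^+)=2\iint K_0\,d\nu^-(x)\,d\nu^+(z)\,,\quad K_0=\frac1{1-2\ip xz+|x|^2|z|^2}\,.
\]

Let $Y(x)=\chi(|x|)x$, where $\chi=1$ on $[0,\frac12]$ and $\chi=0$ on $[1,\infty)$. The flow of $Y$ dilates the inner part of $\hat\Gamma$ and preserves the rest. It does not change $E(\Gamma^\pm)$. Differentiating $tK_0(tx,z)$ at $t=1$ therefore gives
\[
\int_{\hat\Gamma}\ip{\HH}{Y}\,ds=2\iint K_1\,d\nu^-\,d\nu^+\,,\qquad K_1=(1-|x|^2|z|^2)K_0^2\,.
\]

To estimate these double integrals, orient the two arcs in $B_{1/2}$ from $-e_1/2$ to $e_1/2$. Then
\begin{equation}\label{EQnu}
\int f\,d\nu^\pm=\int f(\bar x)(1-\tau_1)\,ds+\int\big(f(x)-f(\bar x)\big)\,ds\,.
\end{equation}
The measure $(1-\tau_1)\,ds$ is non-negative and has mass $\ell^\pm\le C$. On each arc $\int|x^\perp|\,ds\le C\omega$ and $|x^\perp|\le C\sqrt{\ell^\pm}$. The kernels $K_j$ are smooth positive functions of $\ip xz$ and $|x|^2|z|^2$. Thus $K_j(x,\bar z)-K_j(\bar x,\bar z)=O(|x^\perp|^2)$, and symmetrically in $z$, while the mixed second difference is $O(|x^\perp||z^\perp|)$. Using \eqref{EQnu} in both variables yields
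\[
\iint K_j\,d\nu^-\,d\nu^+=c_j\,\ell^-\ell^++O\big(\omega\sqrt{\ell^-\ell^+}+\omega^2\big)\,,\qquad c_j\asymp1\,.
\]
This proves \eqref{EQsplit}, and also $\ell^-\ell^+\le C|\int_{\hat\Gamma}\ip\HH Y\,ds|+C\omega^2$.

Now put $X(x)=\chi(8|x|)x$. The field $Y-X$ is supported in $A_{20}$, where its normal part along $\hat\Gamma$ is $O(\omega)$. So replacing $Y$ by $X$ costs $O(\omega^2)$. Let $U_1$ be the potential in \eqref{EQdiff} for the pair $\Gamma,\hat\Gamma$. Expanding it in $u$ shows that on $B_{1/8}$
\[
|U_1|+|\ip{\nabla U_1}x|\le C(\omega|x^\perp|+\omega^2)\,,\qquad|\nabla U_1|\le C\omega\,.
\]
Integration by parts and \eqref{EQL1} give
\[
\int\ip{\HH_\Gamma-\HH_{\hat\Gamma}}X\,ds=2\int\big(\ip{\nabla U_1}X+U_1\dv_\tau X\big)\,ds=O(\omega^2)\,,
\]
and \eqref{EQpoho} follows.

Finally, the potential for the pair $\hat\Gamma,\Gamma^-$ is $U_2=\int K_0(\cdot,z)\,d\nu^+(z)$. We have $U_2(0)=\ell^+$, and $|\nabla U_2|\le C(\ell^++\omega)$ by \eqref{EQnu}. Inserting $U_1+U_2$ into \eqref{EQdiff} gives \eqref{EQinner}.
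\end{proof}

We apply this to the neck around the smallest bubble. Nothing is assumed about the number or arrangement of the other bubbles.

\begin{prop}[Repulsion]\label{PRrep}
Let $\gamma_k$ be long knots through $0$ with
\[
c\le|\kappa(0)|\le\|\kappa\|_\infty\le C\,,\qquad\|\HH\|_2\le g\,,\qquad0<g\to0\,.
\]
After passing to a subsequence and rotating, there are radii $r\asymp g^{-4/13}$ and maps \eqref{EQPhi} with $|p|+|q|\le C/r$ such that $\Gamma=\Phi(\gamma/r)$ is an $\omega$-neck, with
\begin{equation}\label{EQsizes}
\omega\asymp r^{-a}\asymp gr^{3/2}\,,\qquad\ell^-\asymp1/r\,,\qquad\ell^+\le Cgr\,.
\end{equation}
At points of $\Gamma$ with $|x|\le cg^{-1/2}/r$ we have
\begin{equation}\label{EQpoint}
|\kappa|\le\frac C{|x|+1/r}\,,\qquad|\tau^\perp|+|x||\kappa|\le C\omega W(|x|)\,.
\end{equation}
\end{prop}
\begin{proof}
\emph{Step 1: choice of the neck.} By Lemma \ref{LMthird}, $\gamma_k$ converges in $C^2_{\rm loc}$ to a curve $\beta$ of finite energy with $\kappa(0)\ne0$. Choose $\mu$ such that the energy of $\beta$ outside $B_{\varepsilon_1\mu/2}$ is less than $\varepsilon_1$. The integrands in \eqref{EQcos} are uniformly bounded, so any fixed compact set of radii in $[\mu,\infty)$ is $\varepsilon_1$-flat for large $k$. Since $g>0$, not all radii are. Hence there are $R\to\infty$ such that all radii in $[\mu,R]$ are $\varepsilon_1$-flat but some radius in $[R,2R]$ is not. By Lemma \ref{LMconc}(ii), $|\kappa|\le C/(1+|x|)$ on $\gamma\cap B_R$.

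Let $\sigma\in[R^{-1/2},1]$ be minimal such that \eqref{EQouter} holds for some line. Define $r$ by
\[
r^{-a}=gr^{3/2}+\sigma(r/R)^a\,.
\]
Then $r\to\infty$ and $r\le R^{9/14}$. Considering which of the two terms is larger, we get
\begin{equation}\label{EQr}
g^{14/13}\le r^{-2a}\le Cg^{14/13}+2\sigma R^{-a}\,.
\end{equation}
Proposition \ref{PRdecay} and Lemma \ref{LMstraight} provide $\Phi$, with $|p|+|q|\le C/r$, such that $\Gamma$ satisfies \eqref{EQW} with $\omega=Cr^{-a}$.

The map $\Phi$ has bounded distortion on $B_{cr}$. So the first bound in \eqref{EQpoint} holds for $|x|\le c\min\{r,R/r\}$. In this range the second bound follows from the first where $\omega W(|x|)\ge c$, and from Lemma \ref{LMgraph} at scale $|x|$ elsewhere. The same lemma shows that $\Gamma$ is an $\omega$-neck, once $\omega$ is enlarged by a constant factor.

\emph{Step 2: the balance of forces.} A fixed arc of $\beta$ through $0$ has positive excess, and $r\Phi(\cdot/r)$ converges to a translation. Thus $\ell^-\ge c/r$. On $\Gamma\cap B_1$, \eqref{EQpoint} gives
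\[
1-\tau_1\le C\min\{1,(r|x|)^{-2a}\}\,,\qquad|Px|\le C|x|\min\{1,(r|x|)^{-a}\}\,.
\]
Hence $\ell^-\le C/r$ and, since $a>3/2$, $\|Px\|_{L^2(B_1)}\le Cr^{-3/2}$. Also $\|\HH_\Gamma\|_{L^2(B_1)}\le Cgr^{3/2}$. Put $v=\ell^+/r$. From \eqref{EQpoho} and \eqref{EQr},
\begin{equation}\label{EQv1}
v\le Cg+C\sigma R^{-a}\,.
\end{equation}

Next we bound $\sigma$ in terms of $v$. We have $\iota\Phi(x/r)=r\,\iota(x-rp)-q$, and therefore
\begin{equation}\label{EQexout}
\ex\big(\iota(I-rp)\big)\le v\qquad\text{for every arc }I\subset\gamma\setminus B_{5r}\,.
\end{equation}
Here $|rp|\le C$. By \eqref{EQca}, the image of $\gamma\setminus B_R$ lies in such an inverted arc which passes through $0$ and has length at most $C/R$. It is therefore within $C\sqrt{v/R}$ of a line $l$ through $0$. Inverting back gives $\dist(x,l)\le C\sqrt{v/R}\,|x|^2+C$ on $\gamma\setminus B_R$. Together with \eqref{EQv1} and Young's inequality, this shows
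\begin{equation}\label{EQv2}
\sigma\le C\sqrt{Rv}+CR^{-1/2}\,,\qquad v\le Cg+CR^{-9/4}\,.
\end{equation}

\emph{Step 3: the neck is long.} We claim that $R\ge cg^{-1/2}$. Otherwise $gR^2\to0$ along a subsequence. Then $\|\HH_{\gamma/R}\|_2\to0$, and $R^2v\to0$ by \eqref{EQv2}.

If the curvature of $\gamma/R$ were unbounded on some $A_M$, Lemma \ref{LMconc}(i) would give a bubble there. Its size would be at least $c/R$, because $\gamma$ has bounded curvature. Then \eqref{EQbub} and \eqref{EQexout} would give $Rv\ge c/R$, which is false. So $\gamma/R$ converges in $C^2$ on every $A_M$. By \eqref{EQexout} the limit is a line. Hence $E(\gamma/R;A_M)\to0$ for all $M$, and all radii in $[R,2R]$ are $\varepsilon_1$-flat for large $k$. This contradicts the choice of $R$.

Now \eqref{EQv2} gives $v\le Cg$ and $\sigma R^{-a}\le Cg^{9/8}$. As $9/8>14/13$, \eqref{EQr} yields $r\asymp g^{-4/13}$, and \eqref{EQsizes} follows. Finally $g^{-1/2}/r\le C\min\{r,R/r\}$, so \eqref{EQpoint} holds in the stated range.
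\end{proof}

\section{Proof of the main theorems}

We first transfer Proposition \ref{PRrep} to bounded knots. Let $\gamma_k$ have length one, put $\lambda=\|\kappa\|_\infty^{-1}$, and suppose that $G=G_k$ satisfies
\begin{equation}\label{EQsetup}
\lambda\to0\,,\qquad\|\HH\|_2\le G\,,\qquad G\ge\lambda^{5/3}\,,\qquad\lambda^{3/2}G\to0\,.
\end{equation}
Translate a point of maximal curvature to $0$. Let $y\in\gamma$ be farthest from $0$, and put $\Theta(x)=\iota(\iota x-\iota y)$. Then $|y|\asymp1$, $\Theta(0)=0$, $\Theta(y)=\infty$, and $|\Theta'|=|y|^2/|x-y|^2\ge\frac14$ on $\gamma$. The curvature of $\Theta(\gamma)$ is at most $C(|\kappa|+1)$, and equals $\lambda^{-1}+O(1)$ at $0$.

Proposition \ref{PRrep} thus applies to $\Theta(\gamma)/\lambda$ with $g=8\lambda^{3/2}G$. Note that $\lambda r\le C\lambda^{1/39}\to0$. Let $\Xi=\Theta^{-1}(\lambda r\,\Phi^{-1}(\cdot))$, so that $\Xi(\Gamma)=\gamma$, and put
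\[
\gamma^+=\Xi(\Gamma^+)\,,\qquad z=\Xi(0)=O(\lambda)\,.
\]
The bounded knot $\gamma^+$ agrees with $\gamma$ outside $B_{C\lambda r}$ and has curvature at most $C/\lambda$. The map $x\mapsto\iota(\Xi(\iota x)-z)$ fixes $\infty$, so it is a similarity. Its ratio is $|\Xi'(0)|^{-1}\asymp(\lambda r)^{-1}$. By \eqref{EQsizes},
\begin{equation}\label{EQkey}
\text{every arc of }\iota(\gamma^+-z)\text{ has excess at most }C\lambda^{1/2}G\,.
\end{equation}

\begin{proof}[Proof of Theorem \ref{TMcurv}]
If the estimate fails, there are knots of length one, at distance at least $\delta$ from all circles, with $\lambda G^2\to0$ for $G=1+\|\HH\|_2$. They satisfy \eqref{EQsetup}. By \eqref{EQca} they converge uniformly to a Jordan curve through $0$. By \eqref{EQkey} its image under $\iota$ is a line. So the limit is a circle, a contradiction.
\end{proof}

We need the \L ojasiewicz--Simon inequality of \cite{B12} with a weaker norm. It follows from the reduction in \cite{Si} and a duality argument. Put
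\[
N(\gamma)=\sup\Big\{\int_\gamma\ip\HH\psi\,ds:\|\psi\|_{H^3(\gamma)}\le1\Big\}\le\|\HH\|_2\,.
\]

\begin{lem}\label{LMls}
Let $\gamma_k$ be knots in a fixed ball, with bounded curvature and $\|\HH\|_2\to0$. Then a subsequence converges in $C^2$ to a smooth critical knot $\beta$, and for some $\alpha>0$
\[
|E(\gamma_k)-E(\beta)|\le CN(\gamma_k)^{1+\alpha}+CN(\gamma_k)\|\HH\|_2\,.
\]
If $\beta$ is a circle, then $E(\gamma_k)\le C\|\HH\|_2^2$.
\end{lem}
\begin{proof}
By Lemma \ref{LMthird} the knots are bounded in $H^3$. By \eqref{EQql} the limit $\beta$ is critical, hence smooth. Write $\gamma_k$ as the normal graph of $u_k$ over $\beta$. Then $u_k$ is bounded in $H^3$ and tends to zero in $C^{2,1/4}$.

Let $M(u)$ be the $L^2(\beta)$-gradient of $\mathcal E(u)=E(\beta+u)$. By \eqref{EQql}, $M\colon H^3\to L^2$ is analytic near $0$, the operator $M'(0)$ is Fredholm of index zero, and $M(u_k)-M'(0)u_k\to0$ in $L^2$. Let $\Pi$ be the orthogonal projection onto $\ker M'(0)$. As $M'(0)+\Pi$ is invertible, $u_k\to0$ in $H^3$.

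Let $\Psi$ be the local inverse of $M+\Pi$, and put $u=u_k$ and $\tilde u=\Psi(\Pi u)$. Then
\[
M(u)=A(u-\tilde u)\,,\qquad M(\tilde u)=\Pi(u-\tilde u)\,,
\]
where $A$ is the average of $M'+\Pi$ over the segment from $\tilde u$ to $u$. It is a symmetric isomorphism $H^3\to L^2$ with uniformly bounded inverse. Hence $\|u-\tilde u\|_{H^3}\le C\|\HH\|_2$. Pairing $M(u)$ with $A^{-1}(u-\tilde u)$ gives $\|u-\tilde u\|_2\le CN$. Consequently
\[
|\mathcal E(u)-\mathcal E(\tilde u)|\le CN\|\HH\|_2\,,\qquad\|M(\tilde u)\|_2\le CN\,.
\]
The function $f=\mathcal E\circ\Psi$ on $\ker M'(0)$ is analytic, and $|\nabla f(\Pi u)|\le CN$. The finite-dimensional \L ojasiewicz inequality gives $|\mathcal E(\tilde u)-\mathcal E(0)|\le CN^{1+\alpha}$.

Suppose $\beta$ is a circle, and map it to the axis. By \eqref{EQcos}, a null direction $\psi$ of the Hessian keeps $\theta$ zero to first order. This means $\psi'(s)+\psi'(t)=2(\psi(s)-\psi(t))/(s-t)$, so $\psi$ is a polynomial of degree at most two. The kernel is therefore the tangent space of the family of circles. These circles fill a neighbourhood of $0$ in $\Psi(\ker M'(0))$, and so $f\equiv0$.
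\end{proof}

\begin{proof}[Proof of Theorem \ref{TMcompact}]
We may assume that no $\gamma_k$ is a circle. Send a point of $\gamma_k$ to $\infty$, and apply a similarity to arrange $|\kappa(0)|=\|\kappa\|_\infty=1$. By Lemma \ref{LMthird} the knots converge in $C^2_{\rm loc}$ to a complete unbounded curve which is not a line.

Now invert about a point off this curve. We obtain critical knots with length $\asymp1$ whose Hausdorff limit is not a circle. Theorem \ref{TMcurv} bounds their curvature. They are stationary solutions of \eqref{EQflow}, so Theorem \ref{TMlocal} bounds all derivatives. A subsequence converges smoothly, and the limit is embedded by \eqref{EQca}.

By Lemma \ref{LMls} the energy is eventually constant along a subsequence. This excludes infinitely many distinct critical values in $[0,\Lambda]$.
\end{proof}

In particular there is a least positive critical value $e_*$, and $\CS$ has finitely many elements below any bound. We also obtain a gradient inequality for a single bubble.

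\begin{cor}\label{CYbubble}
Suppose that $\beta_k$ has a bubble at $0$ of size $1$. Put
\[
\mathcal A=\|(1+|x|)^3\HH\|_2\,,\qquad\mathcal B=\int_{\beta_k}(1+|x|)^{-1/2}|\HH|\,ds\,,
\]
and suppose that $\mathcal A\to0$. Then there are a critical value $e\ge e_*$ and $\alpha>0$ such that $|E(\beta_k)-e|\le C\mathcal B^{1+\alpha}+C\mathcal A\mathcal B$ along a subsequence.
\end{cor}
\begin{proof}
Let $J$ be an inversion about a point off the limit curve, and put $\gamma_k=J(\beta_k)$. By \eqref{EQcov}, $\|\HH_{\gamma_k}\|_2\le C\mathcal A$. The limit of $\gamma_k$ is not a circle, so Theorem \ref{TMcurv} and Lemma \ref{LMls} apply. It remains to show that $N(\gamma_k)\le C\mathcal B$.

Let $y_k\in\beta_k$ be farthest from $0$, possibly $y_k=\infty$, and let $\|\psi\|_{H^3(\gamma_k)}\le1$. There is a conformal Killing field $Z$ with bounded coefficients whose restriction to $\gamma_k$ has the same $2$-jet as $\psi$ at $J(y_k)$. Indeed, translations prescribe the value, rotations and dilations the first derivative, and special conformal fields the second. Since $\gamma_k$ is bounded in $H^3\subset C^{2,1/2}$,
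\[
|\psi-Z|(Jx)\le C|Jx-Jy_k|^{5/2}\le C(1+|x|)^{-5/2}\qquad\text{for }x\in\beta_k\,.
\]
The bound now follows from $\int\ip\HH Z\,ds=0$ and \eqref{EQcov}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{TMloj}]
We argue by induction, assuming the theorem for $\Lambda-e_*/2$. It is vacuous for negative bounds. If it fails for $\Lambda$, there are knots of length one with
\[
\dist(E(\gamma_k),\CS)>kG^{1+1/k}\,,\qquad G=\|\HH\|_2\,.
\]
Then $0<G\to0$. It suffices to show that $\dist(E(\gamma_k),\CS)\le CG^{1+\alpha}$ along a subsequence, for some $\alpha>0$. If the curvature is bounded, this is Lemma \ref{LMls}. So assume $\lambda\to0$, with the maximum of $|\kappa|$ attained at $0$.

If $G\le\lambda^{5/3}$, apply Corollary \ref{CYbubble} to $\gamma_k/\lambda$. Here
\[
\mathcal A\le C\lambda^{-3/2}G\to0\,,\qquad\mathcal B\le C\lambda^{3/2}G|\log\lambda|^{1/2}\,.
\]
Thus $\mathcal B\le CG$ and $\mathcal A\mathcal B\le CG^2|\log G|^{1/2}$, which suffices.

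We are left with the case \eqref{EQsetup}, in which $g\le CG^{19/10}$. By \eqref{EQsplit} and \eqref{EQsizes},
\begin{equation}\label{EQsum}
|E(\gamma)-E(\Gamma^-)-E(\gamma^+)|\le Cg\,.
\end{equation}
We estimate the two pieces in turn.

\emph{The inner piece.} The first bound in \eqref{EQpoint} gives $\|\kappa\|_{L^2(\Gamma\cap B_1)}\le Cr^{1/2}$, and \eqref{EQsizes} gives $(\ell^++\omega^2)r^{1/2}\le C\omega$. By \eqref{EQinner} and Lemma \ref{LMgraph}, $\|\HH_{\Gamma^-}\|_{L^2(B_1)}\le C\omega$. Outside $B_1$ the knot $\Gamma^-$ is straight, so \eqref{EQH} and \eqref{EQL1} give $|\HH_{\Gamma^-}|\le C\omega|x|^{-4}$. For $\beta_k=r\Gamma^-$ we deduce
\[
\mathcal A\le Cgr^3\le Cg^{1/13}\,,\qquad\mathcal B\le Cg|\log g|^{1/2}\,.
\]
By Corollary \ref{CYbubble} there is a critical value $e\ge e_*$ with
\begin{equation}\label{EQin}
|E(\Gamma^-)-e|\le Cg\,.
\end{equation}

\emph{The outer piece.} We have $\|\HH_{\Gamma^+}\|_{L^2(B_8)}\le C\omega$, by Lemma \ref{LMgraph} and, on the straight part, by \eqref{EQH} and \eqref{EQL1}. The knots $\Gamma$ and $\Gamma^+$ differ only in $B_5$. For $8\le|x|\le cg^{-1/2}/r$ we use $|P(y-x)|\le|y^\perp|+|x^\perp|+C|\tau^\perp||x|$ for $y\in B_5$. Together with \eqref{EQW} and \eqref{EQpoint} this gives
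\[
|\HH_\Gamma-\HH_{\Gamma^+}|\le C\omega|x|^{a-3}\,,
\]
and the right side has $L^2$ norm at most $C\omega$.

Put $\rho=c\min\{\lambda g^{-1/2},1\}$, so that $\rho/(\lambda r)\to\infty$. On $B_\rho$ the conformal factor of $\Xi^{-1}$ is comparable to $(\lambda r)^{-1}$. Hence
\[
\|\HH_{\gamma^+}\|_{L^2(B_\rho)}\le G+C\omega(\lambda r)^{-3/2}\le CG\,.
\]

As in \eqref{EQnu}, arclength on $\Gamma$ minus arclength on $\Gamma^+$ has norm at most $C(\ell^-+\omega)\le C/r$ as a functional on $C^1(B_5)$. Outside $B_\rho$, the potential \eqref{EQdiff} of the pair $\gamma,\gamma^+$ therefore satisfies $|U|\le C\lambda|x|^{-2}$ and $|\nabla U|\le C\lambda|x|^{-3}$. Altogether,
\begin{equation}\label{EQout}
\|\HH_{\gamma^+}\|_2\le CG+C\lambda\rho^{-5/2}+C\lambda\rho^{-2}\|\kappa\|_{L^2(\gamma\setminus B_\rho)}\,.
\end{equation}
By Lemma \ref{LMconc}(iv) the last norm is at most $C\lambda^{-1/2}$. We distinguish two cases.

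Suppose first that $G^2\ge c\lambda$. Then $\rho\asymp\lambda g^{-1/2}$, and \eqref{EQout} gives $\|\HH_{\gamma^+}\|_2\le CG$. By \eqref{EQsum} and \eqref{EQin}, $E(\gamma^+)\le\Lambda-e_*/2$ for large $k$. The induction hypothesis gives $\dist(E(\gamma^+),\CS)\le CG^{1+\alpha}$.

Suppose instead that $G^2/\lambda\to0$. Then $\rho\asymp1$ and $\|\HH_{\gamma^+}\|_2\to0$. The bound in \eqref{EQkey} is now $o(\lambda)$. A bubble of $\gamma^+$ would have size at least $c\lambda$, which \eqref{EQbub} excludes. So $\gamma^+$ has bounded curvature, and by \eqref{EQkey} it converges to a circle. Lemma \ref{LMls} and \eqref{EQout} give
\[
E(\gamma^+)\le C(G+\lambda)^2\le CG^{6/5}\,.
\]

Since $e+\CS\subset\CS$, in both cases \eqref{EQsum} and \eqref{EQin} complete the induction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{TMflow}]
Put $G(t)=\|\HH\|_2$, $E_\infty=\lim E(\gamma_t)$ and $D(t)=E(\gamma_t)-E_\infty$, so that $D'=-G^2$. If $D$ vanishes at some time, the solution is stationary from then on. So assume $D>0$.

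By Lemma \ref{LMarea}, the function $f(t)=\CF(\gamma_t)\asymp L^2$ is locally Lipschitz, with $|f'|\le Cf^{1/4}G$. Since $\int G^2\,dt<\infty$, this gives $L^3\le C(1+t)$, and hence $\liminf L^3G^2=0$. Theorem \ref{TMloj} shows that $E_\infty\in\CS$. As $\CS$ is discrete, $D=\dist(E(\gamma_t),\CS)$ for large $t$. Applying Theorem \ref{TMloj} again,
\[
|(\log f)'|\le CL^{-3/2}G=\frac{CG^2}{L^{3/2}G}\le-CD^{-1/(1+\alpha)}D'\,.
\]
The right side is integrable. Therefore $L\asymp1$ and $\int_0^\infty G\,dt<\infty$. By Lemma \ref{LMarea}, $\gamma_t$ is Cauchy in the Hausdorff distance. By \eqref{EQca} its limit $\gamma_\infty$ is a Jordan curve.

In the exceptional case $\gamma_\infty$ is a circle, which is critical. Otherwise the curvature is uniformly bounded at all large times with $G\le1$. This follows from Theorem \ref{TMcurv} if $\gamma_\infty$ is not a circle, and from Lemma \ref{LMconc}(ii) if $E_\infty=0$. Since $\int G^2\,dt<\infty$, every sufficiently late interval of any fixed length contains such a time. Theorem \ref{TMlocal} therefore bounds all derivatives of the curvature for all large $t$. Thus $\gamma_t\to\gamma_\infty$ smoothly, and $\gamma_\infty$ is critical because $\liminf G=0$.
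\end{proof}

\end{document}
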